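\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bP}{\mathbf P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bp}{\mathbf p}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\br}{\mathbf r}
\newcommand{\bz}{\mathbf z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
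\newcommand{\cX}{\mathcal X}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Global selection of pulled pattern-forming fronts\\ in the FitzHugh--Nagumo system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that generic steep initial data in the FitzHugh--Nagumo system converge to a pulled pattern-forming front. The data may be compactly supported, and need not be small or close to a front. The result holds throughout the pulled regime, whenever the time scales are sufficiently separated. We identify the front position up to $O(t^{-1+\delta})$, including Bramson's logarithmic delay and the correction predicted by Ebert and van Saarloos. For smooth data, the selected wave train fills a region of length proportional to $t$, where we compute its phase. The proof combines a nonlinear coercivity estimate, valid for large disturbances of the wake, with energy estimates in self-similar variables and a rigidity argument at the interface.
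\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state grows and spreads. In an oscillatory medium it leaves a periodic pattern behind. Fronts describing this process exist for a continuum of speeds, each with its own wave number, and the \emph{marginal stability conjecture} \cite{DL,vS} predicts which of them is observed. In the pulled case it says that steep data select the front traveling at the linear spreading speed. Ebert and van Saarloos \cite{EvS} refined the prediction to a universal expansion of the front position.

For the Fisher--KPP equation these predictions are theorems \cite{Br,NRR}, proved with probabilistic tools or comparison principles. Without such tools, Avery and Scheel \cite{AS} and Avery \cite{Av} proved selection from open sets of steep data near a front, provided the wake is constant and exponentially stable.

For pattern-forming fronts, the closest results concern the FitzHugh--Nagumo system. Avery, Carter, de Rijk and Scheel \cite{ACRS} proved that its pulled fronts are stable against small perturbations which preserve the tail. This excludes steep data. Their spectral hypotheses were verified in \cite{Sync,Spec}. Avery, Carter and de Rijk \cite{ACR} proved that its \emph{pushed} fronts attract nearby data, including some supported on a half-line. Selection of pulled pattern-forming fronts has remained open; see the discussion in \cite{ACRS} and \cite[Conjecture 6.5]{AHS}.

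We solve this problem for the FitzHugh--Nagumo system
\begin{equation}\label{fhn}
u_t=u_{xx}+f(u)-w,\qquad w_t=\eps(u-\gamma w),\qquad f(u)=u(u+a)(1-a-u),
\end{equation}
abbreviated as $\bu_t=D\bu_{xx}+\bF(\bu)$ with $\bu=(u,w)$ and $D=\mathrm{diag}(1,0)$. Throughout,
\[
\tfrac13<a<\tfrac12,\qquad 0<\gamma<4,\qquad \alpha=a(1-a),\qquad\beta=1-2a .
\]
This is the pulled regime. For $0<a<\frac13$ the system has faster, pushed fronts \cite{CS}.

\paragraph{Existence of pulled fronts.}
Let $\eta_0=\sqrt\alpha$ and $c_0=2\eta_0$. The linear spreading speed $c$ and the decay rate $\eta$ are the solution near $(c_0,\eta_0)$ of the double root conditions
\begin{equation}\label{root}
\eta^2-c\eta+\alpha=\frac\eps m,\qquad c-2\eta=\frac{\eps c}{m^2},\qquad\text{where } m=c\eta+\eps\gamma .
\end{equation}
The effective diffusivity in the leading edge is $d=(1-\eps c^2/m^3)/(1-\eps/m^2)$.

\begin{theorem}[{\cite[Theorem 1.2]{CS}, as stated in \cite[Theorem 1.1]{ACRS}}]\label{t:ex}
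For small $\eps>0$, \eqref{fhn} has two traveling fronts $\bu_\pm(x-ct)$. As $y\to-\infty$, they converge exponentially to translates of one periodic wave train $\bu_{\rm wt}$. As $y\to\infty$, $e^{\eta y}\bu_\pm(y)$ approaches an affine function. After a translation, $e^{\eta y}u_\pm(y)=A_\pm y+o(1)$ with $A_-<0<A_+$.
\end{theorem}

\paragraph{Selection of pulled fronts --- main result.} Set
\begin{equation}\label{X}
X(t)=ct-\frac3{2\eta}\log t-\frac{3\sqrt\pi}{\eta^2\sqrt{d\,t}} .
\end{equation}
Informally, we prove the following.

\begin{theorem}
Fix $\eps>0$ small. For an open and dense set of bounded initial data that decay sufficiently fast as $x\to\infty$, the solution of \eqref{fhn} converges to $\bu_+$ or $\bu_-$ in a frame located at $X(t)+x_\infty$. Every nontrivial, nonnegative, compactly supported stimulus $(u_0,0)$ selects $\bu_+$ once $\eps$ is small enough.
\end{theorem}

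The precise statement is Theorem~\ref{t:main}. Unlike the selection results in \cite{AS,Av,ACR}, it does not assume that the solution starts near a front.

\section{Overview, challenges, setup, and main result}

\subsection{Challenges and strategy}

\paragraph{The wake.} The logarithmic delay keeps shifting the phase of the pattern, so the difference between the solution and the front does not become uniformly small. We do not try to make it small. Instead, we show that in the weight $e^{\eta y}$, $y=x-ct$, the wave train damps disturbances of \emph{any} bounded size. The weighted energy goes back to Fife and McLeod \cite{FM}. We bound it from below by completing a square, in the spirit of \cite{HR,LMN}.

\paragraph{The leading edge.} Ahead of the interface, the weighted equation behaves like the heat equation on a half-line with a Dirichlet condition. As in \cite{EvS,AS,NRR}, we match a Gaussian tail to the front. We control the error by an energy together with finitely many Hermite moments, an idea familiar from the use of scaling variables in \cite{GW}. The same estimate, run in backward self-similar variables, carries information from the scale $\sqrt t$ down to the interface.

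\paragraph{Large data.} We must show that the solution approaches a front in the first place. The linear estimates imply that $e^{\eta y}u\approx Ay$ on intermediate scales. For $\eps=0$, the sliding method \cite{BH} shows that an ancient solution with this behavior is a front or zero. By compactness this remains approximately true for small $\eps$. It yields both an upper bound on the front position and closeness to a front.

\subsection{Function spaces and notation}

We write $\|\cdot\|$ for the norm of $L^2(\R)$, and set
\[
y_\pm=\max\{\pm y,0\},\qquad \jy=1+y_+,\qquad \omega(y)=\min\{e^{\eta y},e^{\eta y/2}\},\qquad \cD(g)=\|g_y\|^2+\|\jy^{-1}g\|^2 .
\]
Initial data are taken from the space $\cX$ of measurable functions with
\[
\|\bu_0\|_\cX=\|\bu_0\|_{L^\infty}+\int_0^\infty x\,\sup_{x'\ge x}e^{\eta x'}|\bu_0(x')|\,dx<\infty .
\]
A bounded function is \emph{steep} if it is $O(e^{-\nu x})$ as $x\to\infty$ for some $\nu>\eta$. Steep functions belong to $\cX$. By Duhamel's formula and Gronwall's inequality, the flow preserves steepness, and on finite time intervals it is Lipschitz on bounded subsets of $\cX$.

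Constants $C,\theta>0$ are \emph{universal}: they depend only on $a$ and $\gamma$, and on further parameters only where indicated. Constants in $\lesssim$ may depend on the solution, but not on $t$ or $y$.

For large $r$, the rectangles $\{|u|\le r,\ |w|\le2r/\gamma\}$ are contracting \cite{RS}. So there is a universal $M\ge1$ such that every bounded solution eventually satisfies $|\bu|\le M$, and one time unit later $|u_x|\le C$. For fixed $\eps>0$, the entry time is uniform on bounded sets of data. If $w_0=0$ and $\eps\ge0$ is small in terms of $\|u_0\|_{L^\infty}$, the entry time can be taken to be $1$. Indeed, then $|w|\le1$ on $[0,1]$, and the cubic term bounds $u(\cdot,1)$ universally.

\subsection{Main result --- precise statement}

\begin{theorem}[Selection]\label{t:main}
There is $\eps_0=\eps_0(a,\gamma)>0$ such that for each $0<\eps<\eps_0$ there is a continuous function $A\colon\cX\to\R$ with the following properties. Let $\bu$ solve \eqref{fhn} with initial value $\bu_0\in\cX$.
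\begin{enumerate}
\item[(i)] If $A(\bu_0)\ne0$ has sign $\pm$, and $x_\infty=\eta^{-1}\log(A(\bu_0)/A_\pm)$, then
\begin{equation}\label{conv}
\sup_{y\in\R}\ \omega(y)\,\big|\bu(X(t)+x_\infty+y,t)-\bu_\pm(y)\big|\longrightarrow0\qquad(t\to\infty).
\end{equation}
If $\bu_0$ is steep, the supremum is $O(t^{-1+\delta})$ for every $\delta>0$.
\item[(ii)] If $A(\bu_0)=0$, then $\sup_y\omega(y)|\bu(X(t)+y,t)|\to0$.
\item[(iii)] The set $\{A\ne0\}$ is open and dense in $\cX$. Its compactly supported elements are dense among all compactly supported data.
\item[(iv)] Suppose $u_0\not\equiv0$ is bounded, does not change sign, and vanishes for large $x$. Then $A(u_0,0)$ is nonzero and has the sign of $u_0$ for all $0<\eps<\eps_1(a,\gamma,u_0)$.
\end{enumerate}
\end{theorem}

For compactly supported data, reflection gives the same description of the left-moving front. The rate in (i) shows that the last term of \eqref{X} is sharp. Without it, the error in \eqref{conv} is of exact order $t^{-1/2}$ for steep data.

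The next result describes the pattern. Here $c_g<0$ is the group velocity of $\bu_{\rm wt}$ in the frame of speed $c$.

\begin{theorem}[Wave number and phase in the wake]\label{t:wake}
For each small $\eps>0$ there is $\kappa\in(0,|c_g|)$ with the following property. If $\bu_0$ is steep, has bounded derivatives of all orders, and $A(\bu_0)\neq0$, then for every $\delta>0$
\[
\sup_{y\ge-\kappa t}\Big|\bu(X(t)+x_\infty+y,t)-\bu_\pm\Big(y+\frac3{2\eta}\log\Big(1-\frac{y_-}{|c_g|t}\Big)\Big)\Big|=O(t^{-1/2+\delta}).
\]
\end{theorem}

Finally, the decay rate $t^{-3/2}$ of \cite{ACRS} holds near the interface without a smallness assumption.

\begin{theorem}[Global stability]\label{t:stab}
Let $0<\eps<\eps_0$. If $\bu_0-\bu_\pm$ is steep, of any size, then
\[
\sup_y\,\omega(y)\,|\bu(ct+y,t)-\bu_\pm(y)|=O(t^{-3/2}).
\]
\end{theorem}

Theorems~\ref{t:main} and~\ref{t:stab} use no spectral information. Theorem~\ref{t:wake} uses the stability of the wave train proved in \cite{Sync}.

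\subsection{Outline of the paper}
Section~\ref{s:coer} proves the coercivity estimate, and Section~\ref{s:lin} the linear estimates. Theorems~\ref{t:main} and~\ref{t:stab} are proved in Section~\ref{s:nl}, and Theorem~\ref{t:wake} in Section~\ref{s:wake}. Section~\ref{s:disc} states what remains open. Three technical proofs are deferred to the appendices.

\section{The singular limit and nonlinear coercivity}\label{s:coer}

\subsection{Limits of the front profile}

For $\eps=0$ and $w=0$, profiles solve $q''+c_0q'+f(q)=0$. Let $k(q)=\eta_0q(1-q/(1-a))$. Since $a>\frac13$, we have $k(c_0-k')>f$ on $(0,1-a)$. Hence the unstable manifold of $(1-a,0)$ is trapped in $0<-q'<k(q)$ and forms a monotone front \cite{HR}.

The tail of this front is a nonzero multiple of $ye^{-\eta_0y}$. Otherwise it would lie on the curve $-q'=\eta_0q-\beta q^2/\eta_0+O(q^3)$, which is above $k$ because $\beta<a$. The substitution $(q,a)\mapsto(-q,1-a)$ gives a negative front. Thus for each $A\ne0$ there is exactly one monotone front $q_A$ with
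\[
e^{\eta_0y}q_A(y)=Ay+O(1)\qquad(y\to\infty).
\]
We put $q_0=0$. Apart from equilibria, these are the only bounded profiles.

Let $f_*=\max f'=\alpha+\beta^2/3$ and $\bar\eta=\eta_0/\sqrt{f_*}$. Our range of $a$ gives $\frac67<\bar\eta^2<1$. Write $u=\beta/3+\sqrt{f_*/3}\,z$ and multiply $y$ by $\sqrt{f_*}$. The layer equation $u''+c_0u'+f(u)=\rm const$ becomes
\begin{equation}\label{layer}
z''+2\bar\eta z'+z-z^3/3=\rm const .
\end{equation}
A \emph{fold jump} is a decreasing solution of \eqref{layer} from $z=2$ to $z=-1$, or its negative. We also set $\bP_\infty(y)=(y,\ \eps y/m+\eps c/m^2)$.

\begin{lemma}\label{l:lim}
\begin{enumerate}
\item[(a)] For $y\ge0$ we have $e^{\eta y}\bu_\pm=A_\pm\bP_\infty+O(e^{-\eta y/2})$ in $C^1$, uniformly in $\eps$. As $\eps\to0$, $A_\pm\to A_\pm^0\ne0$ and $u_\pm\to q_{A^0_\pm}$ locally uniformly.
\item[(b)] If $\eps_n\to0$ and $y_n\to-\infty$, a subsequence of $u_\pm(\cdot+y_n)$ converges locally uniformly to a fold jump or to a constant with $|z|\ge1$.
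\end{enumerate}
\end{lemma}

\begin{proof}
(a) The fronts are bounded by $M$. They lie in the two-dimensional strong stable manifold of the origin in the traveling-wave equation. Locally, this manifold depends smoothly on $\eps\ge0$, and it equals $\{w=0\}$ at $\eps=0$. Translate the fronts so that they cross the boundary of a fixed small neighborhood of the origin in this manifold at $y=0$. Every limit as $\eps\to0$ is then a bounded nonconstant scalar profile, hence some $q_A$. On the manifold the linear part has the double eigenvalue $-\eta$. Variation of constants gives the expansion, with coefficients that converge along with the orbit.

(b) A limit is a bounded solution of \eqref{layer}, hence an equilibrium or a heteroclinic orbit. Connections between two saddles exist only at the Nagumo speed, which is at most $\sqrt{3/2}<2\bar\eta$. So it suffices to exclude limits that tend, as $y\to\infty$, to a point of the middle branch $|z|<1$, where $f'>0$.

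This branch is normally attracting. Its reduced flow, $cf'(u)\dot u=\gamma f(u)-u$, points toward $u=0$ because $\gamma f(u)/u\le\gamma/4<1$. By Fenichel's theory \cite{Fe}, each compact piece of the branch lies, for small $\eps$, in the interior of a fixed small positively invariant region on which $f'(u)>0$. The front would enter this region near $y_n$ and never leave. But by (a), $f'(u_\pm(-R))<0$ for a fixed large $R$.
\end{proof}

\subsection{Coercivity}

Given Lipschitz functions $u,\bar u$ bounded by $2M$, define
\begin{equation}\label{pot}
v=e^{\eta y}(u-\bar u),\qquad \cV=\alpha-\int_0^1f'\big(\bar u+\tau(u-\bar u)\big)\,d\tau .
\end{equation}

\begin{prop}\label{p:coer}
There are universal $\theta,\delta_0>0$ such that the following holds for small $\eps$.
\begin{enumerate}
\item[(a)] If $\bar u$ is uniformly within $\delta_0$ of a translate of $u_{\rm wt}$ and $v\in H^1$, then $\int v_y^2+\cV v^2\ge\theta\|v\|^2$.
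\item[(b)] Suppose $\bar u=u_\pm$ for $y\le0$, and $|u-u_\pm|+|\bar u-u_\pm|\le\delta_0e^{-3\eta y/5}$ on $\R$. Then $|\cV|\le Ce^{-\eta y_+/2}$, and $\int g_y^2+\cV g^2\ge\theta\cD(g)$ for every $g\in H^1$ that is a multiple of $v$ on $y\le0$.
\end{enumerate}
\end{prop}

Neither part requires $u-\bar u$ to be small in the wake.

\begin{proof}
\emph{Step 1: the wake.} Let $\eta=\eta_0$, and let $\bar u$ be a limit from Lemma~\ref{l:lim}(b). We claim that for a cutoff $\chi$ and $g=\chi v$,
\begin{equation}\label{loc}
\int g_y^2+\cV g^2\ge\theta\int g^2-C\int|\chi\chi'|v^2 .
\end{equation}
In the variables of \eqref{layer}, let $z$ and $z+p$ correspond to $\bar u$ and $u$. The potential becomes
\[
\cV=\bar\eta^2-1+z^2+zp+p^2/3\ \ge\ \bar\eta^2-1+z^2/4 .
\]
For constants with $|z|\ge1$ this exceeds $\frac3{28}$.

By symmetry it remains to treat the decreasing jump. As a function of $z$, its slope $\Pi=-z'\ge0$ satisfies $\Pi(2\bar\eta-\Pi_z)=\frac13(1+z)^2(2-z)$. The function $\underline\Pi=\frac15(2-z)(1+2z)$ obeys
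\[
\tfrac13(1+z)^2(2-z)-\underline\Pi\,(2-\underline\Pi_z)=\tfrac1{75}(2-z)^3\ge0 .
\]
At $z=2$ we have $\Pi_z<-1=\underline\Pi_z$, so $\Pi>\underline\Pi$ just to the left of $2$. Since $\bar\eta<1$, the graphs cannot meet while $\underline\Pi>0$. Thus $\Pi\ge\underline\Pi$ on $[-1,2]$.

Now use $g_y^2\ge2rgg_y-r^2g^2$ with $r=z/2+p/3$. Since $v$ is a multiple of $e^{\bar\eta y}p$, integration by parts gives
\[
\int zgg_y=\frac12\int\Pi g^2,\qquad \int pgg_y=\frac{\bar\eta}3\int pg^2+\frac13\int p\chi\chi'v^2 .
\]
The resulting coefficient of $g^2$ in the lower bound is at least
\[
\cV+\frac{\underline\Pi}2+\frac29\bar\eta p-\Big(\frac z2+\frac p3\Big)^2
=\frac29\Big(p+\frac{3z}2+\frac{\bar\eta}2\Big)^2+\frac{z^2}{20}+\Big(\frac3{10}-\frac{\bar\eta}3\Big)z+\frac{17}{18}\bar\eta^2-\frac45 .
\]
We have $\frac{17}{18}\bar\eta^2-\frac45\ge\frac1{105}$ and $|\frac3{10}-\frac{\bar\eta}3|\le\frac1{30}$. So the expression is at least $\frac1{105}-\frac1{180}=\frac1{252}$. This proves \eqref{loc}. As $p$ is bounded, \eqref{loc} persists, with $\theta/2$, under small changes of $\eta$ and small uniform changes of $\bar u$ on the support of $\chi$.

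\emph{Step 2: the interface.} Let $q=q_{A_\pm^0}$ and $\cV_0=\alpha-f'(q)$. The function $\phi=e^{\eta_0y}|q'|>0$ solves $\phi''=\cV_0\phi$. It grows linearly at $+\infty$ and decays exponentially at $-\infty$. Therefore
\[
\sup_y\int_{-\infty}^y\langle\cdot\rangle^{-2}\phi^2\int_y^\infty\phi^{-2}<\infty .
\]
Under this condition, the weighted Hardy inequality \cite{Mu} gives
\[
\int g_y^2+\cV_0g^2=\int\phi^2\big((g/\phi)_y\big)^2\ge\theta\|\jy^{-1}g\|^2,\qquad g\in H^1 .
\]

\emph{Step 3: gluing.} Fix $R$ large. By Lemma~\ref{l:lim}(b), there is $R_1>0$ such that for small $\eps$, Step 1 applies to $u_\pm$ on every interval of length $2R$ in $y\le-R_1$. Choose $\sum_{j\ge0}\chi_j^2=1$ with $|\chi_j'|\le C/R$ and bounded overlap. Let $\chi_0$ be supported in $y\ge-R_1-R$, and the others in such intervals. On the support of $\chi_0$ we have $|\cV-\cV_0|\le\frac\theta2\jy^{-2}$ once $\delta_0$ and $\eps$ are small.

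Apply Steps 1 and 2 to the functions $\chi_jg$, and use $\sum((\chi_jg)_y)^2=g_y^2+g^2\sum(\chi_j')^2$. All errors are bounded by $CR^{-1}\int_{y<0}g^2$, so they can be absorbed. We obtain $\int g_y^2+\cV g^2\ge\theta\|\jy^{-1}g\|^2$. Since $|\cV|\le C\min\{1,|u|+|\bar u|\}\le C\jy^{-2}$, this implies (b). Part (a) needs only Step 1, since $u_{\rm wt}$ is a limit of translates of $u_\pm$.
\end{proof}

\section{Linear estimates}\label{s:lin}

In a frame of speed $c-\sigma(t)$, and after multiplication by $e^{\eta(x-ct)}$, we are led by \eqref{root} to systems for $\bv=(v,W)$ of the form
\begin{equation}\label{L}
\bv_t+\sigma\bv_y=\cL_+\bv-\binom{\cV v}0+\br,\qquad
\cL_+=\begin{pmatrix}\partial_y^2+\frac{\eps c}{m^2}\partial_y+\frac\eps m&-1\\ \eps&c\partial_y-m\end{pmatrix}.
\end{equation}
We assume $|\sigma|\le2/(\eta t)$ and allow $\eps=0$. We also assume that $\cV(y,t)$ is \emph{admissible}: at each time, $|\cV|\le Ce^{-\eta y_+/2}$, and $\int g_y^2+\cV g^2\ge\theta\cD(g)$ for all $g\in H^1$ that agree with $v$ on $y\le0$.

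We use two examples. One is the potential of Proposition~\ref{p:coer}(b). The other is $\cV=1_{y<0}$, which is admissible for every $v$ by Hardy's inequality. For data and forcing of finite weighted norm, the identities below are justified by mollification and truncation of the weights.

\subsection{An energy estimate}

Let $S=(m-c\partial_y)^{-1}$, so that $Sg(y)=c^{-1}\int_0^\infty e^{-m\tau/c}g(y+\tau)\,d\tau$. Put
\[
Q=v-SW,\qquad Z=W-\eps Sv,\qquad B=1-\eps c^2m^{-2}S .
\]
Since $m^{-1}+cm^{-2}\partial_y-S=-c^2m^{-2}S\partial_y^2$, system \eqref{L} becomes
\begin{equation}\label{QZ}
\begin{aligned}
Q_t+\sigma Q_y&=(Bv)_{yy}-\cV v+r_1-Sr_2,\\
Z_t+\sigma Z_y&=cZ_y-mZ+r_2-\eps S\big[(Bv)_{yy}-Z-\cV v+r_1\big].
\end{aligned}
\end{equation}
We use weights $\rho=e^{\pm y_+/\ell}$ with $\ell\ge\ell_*$, where $\ell_*\ge20/\eta$ is a large universal constant. The operators $S$ and $\partial_yS$ are uniformly bounded on $L^2$ with any of the weights $\rho$, $\rho\jy^{\pm1}$. Define
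\[
N^2=\|\rho v_y\|^2+\|\rho\jy^{-1}v\|^2,\qquad \cH=N^2+\|\rho Z\|^2,\qquad \cF=\|\rho\jy\br\| .
\]
From $Q=(1-\eps S^2)v-SZ$, the identity $Sv=(v+cSv_y)/m$, and the definition of $d$, we get
\begin{equation}\label{err}
\begin{gathered}
\|\rho(Q-v)_y\|+\|\rho\jy^{-1}(Q-v)\|+\|\rho(Bv-v)_y\|\le C(\eps N+\|\rho Z\|),\\
\|\rho(Bv-dQ)\|+|(Bv)(0)|\le C\sqrt\cH .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:en}
There is a universal $K$ such that $E=\|\rho Q\|^2+K\|\rho Z\|^2$ is equivalent to $\|\rho\bv\|^2$ and, if $\ell=\ell(t)$ is such that $\rho_t\le0$,
\begin{equation}\label{en}
\dot E+\theta\cH\le C(\ell^{-2}+|\sigma|\ell^{-1})E+2\int\rho\rho_tQ^2+C\cF^2 .
\end{equation}
\end{lemma}

\begin{proof}
Multiply the first equation of \eqref{QZ} by $\rho^2Q$. The main terms are $-\int(\rho^2Q)_y(Bv)_y-\int\rho^2\cV vQ$. With $Q$ and $Bv$ replaced by $v$, they equal
\[
-\int\big((\rho v)_y^2+\cV(\rho v)^2\big)+\int\rho_y^2v^2\le-\theta N^2+C\ell^{-2}E .
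\]
By \eqref{err}, the replacement costs at most $CN(\eps N+\|\rho Z\|+\ell^{-1}\sqrt E)$. The drift contributes at most $|\sigma|\ell^{-1}E$, and the forcing at most $C\cF\sqrt\cH$. The second equation gives
\[
\tfrac12\tfrac d{dt}\|\rho Z\|^2\le-\tfrac m2\|\rho Z\|^2+C(\eps N+\cF)\|\rho Z\| .
\]
Add $K$ times this inequality. Choose first $K$ large and then $\eps_0$ small.
\end{proof}

\subsection{Forward and backward self-similar variables}

We treat two cases at once, with $\ell=\sqrt{2ds}$ in both. In the \emph{forward} case, $s=t$ and $\rho=e^{y_+/\ell}$. In the \emph{backward} case, $s=t_*-t\le Ct$ and $\rho=e^{-y_+/\ell}$. In both cases $2\rho_t=-\rho y_+/(s\ell)$ and $|\sigma|\le C/s$.

Let $\mathrm{He}_n$ be the Hermite polynomials. Put $h_j=\mathrm{He}_{2j+1}$ in the forward case and $h_j(\zeta)=\mathrm{He}_{2j+1}(\zeta)e^{-\zeta^2/2}$ in the backward case. Define
\[
\psi_j=\ell^{-1/2}h_j(y/\ell),\qquad I_j=\int_0^\infty Q\psi_j\,dy,\qquad \mu(\bv)=\int_0^\infty yQ\,dy .
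\]
In the forward case $I_0=\ell^{-3/2}\mu$.

\begin{lemma}\label{l:mom}
For each $p<\frac72$ there is a functional $\cE$, equivalent to $E$, such that for large $s$
\begin{align}
\dot\cE+\frac ps\cE+\theta\cH&\le\frac CsI_0^2+C\cF^2,\label{E1}\\
\Big|\dot I_0+\frac3{4s}I_0\Big|&\le Cs^{-3/4}\sqrt\cH+Cs^{-1/2}\cF .\label{E2}
\end{align}
The constants and the threshold for $s$ depend only on $a,\gamma,p$.
\end{lemma}

\begin{proof}
The test functions vanish at $y=0$ and solve $\partial_t\psi_j+d\,\partial_y^2\psi_j=-(j+\frac34)s^{-1}\psi_j$. So \eqref{QZ} gives
\[
\dot I_j+\frac{j+\frac34}sI_j=(Bv)(0)\,\partial_y\psi_j(0)+\int_0^\infty(Bv-dQ)\,\partial_y^2\psi_j+(r_1-Sr_2-\cV v-\sigma Q_y)\psi_j\,dy .
\]
We have $|\psi_j|\le C_j\ell^{-3/2}y\rho e^{-y/2\ell}$ and $\|\rho^{-1}\partial_y^2\psi_j\|_{L^2(0,\infty)}\le C_j\ell^{-2}$. By \eqref{err}, the right side is at most $C_j(s^{-3/4}\sqrt\cH+s^{-1/2}\cF)$ in modulus. This includes \eqref{E2}.

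The norm $\|e^{\pm\zeta}g'\|+\|(1+\zeta)^{1/2}e^{\pm\zeta}g\|$ on $(0,\infty)$ defines a space that embeds compactly in $L^2(e^{\pm2\zeta}d\zeta)$. The functionals $\int gh_j$ separate points of the latter space. Indeed, if they all vanish, then the odd extension of $g$, or of $ge^{-\zeta^2/2}$, has an analytic Fourier transform that vanishes to infinite order at $0$. The usual contradiction argument and a rescaling give, for each $\delta>0$, an integer $n$ with
\[
\int_0^\infty\rho^2Q^2\le\delta\int_0^\infty\rho^2\Big(\ell^2Q_y^2+\frac y\ell Q^2\Big)+C_\delta\sum_{j=0}^nI_j^2 .
\]
The remaining parts of $E$ are bounded by $C\cH$. Taking $\delta$ small and $s$ large in \eqref{en} yields
\[
\dot E+\frac4sE+\theta\cH\le\frac Cs\sum_{j=0}^nI_j^2+C\cF^2 .
\]
Put $\cE=E+K'\sum_{j=1}^nI_j^2$. For $j\ge1$ we have $2(j+\frac34)\ge\frac72>p$. So \eqref{E1} follows from Young's inequality when $K'$, and then $s$, are large.
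\end{proof}

\begin{lemma}\label{l:star}
Let $0<\delta\le\frac14$ and $\ell\ge\ell_*$ on $[T,t]$. With the upper sign in the forward case and the lower sign in the backward case,
\begin{equation}\label{star}
s(t)^{\pm3/2}E(t)\le C_\delta\Big(s(T)^{\pm3/2}E(T)+\int_T^ts^{\pm3/2+\delta}\cF^2\,dt'\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $p=3$ and $\mathcal G=I_0^2+s^{-\delta}\cE$. By Young's inequality,
\[
C|I_0|\big(s^{-3/4}\sqrt\cH+s^{-1/2}\cF\big)\le\theta s^{-\delta}\cH+C's^{-1-\delta}I_0^2+C's^\delta\cF^2 .
\]
So \eqref{E1} and \eqref{E2} give $\dot{\mathcal G}+\frac3{2s}\mathcal G\le Cs^{-1-\delta}\mathcal G+Cs^\delta\cF^2$. In both cases $s^{\pm3/2}$ is an integrating factor for $\frac3{2s}$, and $s^{-1-\delta}$ is integrable. Hence $s^{\pm3/2}I_0^2$ is bounded by the right side of \eqref{star}. Insert this bound in \eqref{E1} and integrate.
\end{proof}

\subsection{Consequences}

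Let $\ell_k=2^k\sqrt{2dt}$, $J_0=(-\infty,\ell_0)$, and $J_k=(\ell_{k-1},\ell_k)$ for $k\geq1$. Define
\[
\tn\bv_t=\sum_{k\ge0}\ell_k^{3/2}\|\bv\|_{L^2(J_k)} .
\]
For $\ell\ge\ell_0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{dy}
t^{3/4}\|\bv\|+t^{1/2}\|Q\|_{L^1(0,\infty)}+|\mu(\bv)|\le C\tn\bv_t\le C'\ell^{3/2}\|e^{y_+/\ell}\bv\| .
\end{equation}
We write $\cF_+$ and $\cF_-$ for $\cF$ in the forward and backward cases. All times below exceed a universal constant.

\begin{prop}\label{p:lin}
\begin{enumerate}
\item[(a)] If $\cV=1_{y<0}$, then $\tn{\bv(t)}_t\le C\tn{\bv(T)}_T+C\big(\int_T^t\tau^{7/4}\cF_+^2\,d\tau\big)^{1/2}$ for $t\ge T$.
\item[(b)] If the right side in (a) stays bounded and $\mu(\bv(t))\to0$, then $\tn{\bv(t)}_t\to0$.
\item[(c)] For any admissible $\cV$ and $\ell_*\le\ell\le\sqrt t$, with $s=t-t'+\ell^2/2d$,
\[
\|e^{-y_+/\ell}\bv(t)\|\le C_\delta\ell^{3/2}\Big[t^{-3/2}\tn{\bv(t/2)}_{t/2}+\Big(\int_{t/2}^ts^{\delta-3/2}\cF_-^2\,dt'\Big)^{1/2}\Big].
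\]
\item[(d)] Let $\cV$ be admissible, and let the forward energy $E(T)$ be finite. If $\br=0$, then $\tn{\bv(t)}_t$ is bounded. If $\cF_+\lesssim t^{-9/4}$ and $\mu(\bv(t))\to0$, then $\tn{\bv(t)}_t\lesssim t^{-1+\delta}$ for all $\delta>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Form $J_k$ and $\ell_k$ at time $T$. Write $\bv=\sum\bv^k$, where $\bv^k(T)=1_{J_k}\bv(T)$ and $\bv^0$ carries the forcing. For $\bv^0$ use \eqref{star} with $\delta=\frac14$. For $k\ge1$ and $T\le t\le4^kT$, use \eqref{en} with the fixed weight $e^{y_+/\ell_k}$. The coefficient $\ell_k^{-2}+|\sigma|\ell_k^{-1}$ has a uniformly bounded integral over this interval. For $t\ge4^kT$ use \eqref{star}. By \eqref{dy},
\[
\tn{\bv^k(t)}_t\le C\ell_k^{3/2}\|\bv(T)\|_{L^2(J_k)}\qquad(t\ge T).
\]
Now sum over $k$.

(b) For large $k_0$, the tail $\sum_{k>k_0}\bv^k$ is small in $\tn\cdot_t$, uniformly in $t$, and so is its moment $\mu$. The remaining part has finite forward energy. For it, \eqref{E1} gives $\limsup t^{3/2}\cE\le C\limsup\mu^2$. Let $k_0\to\infty$.

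(c) This is \eqref{star} in the backward case, combined with \eqref{dy}.

(d) The first claim is \eqref{star}. For the second, suppose $|\mu|\lesssim t^{-b}$ with $0\le b<1$. Then \eqref{E1}, with $p>\frac32+2b$, gives $\cE(t)+\int_t^{2t}\cH\lesssim t^{-3/2-2b}$. By \eqref{E2}, $|\dot\mu|\lesssim\sqrt\cH+t^{1/4}\cF_+$. Hence $\int_t^{2t}|\dot\mu|\lesssim t^{-b-1/4}+t^{-1}$, and we can sum over dyadic intervals because $\mu\to0$. Starting from $b=0$, four such steps give $|\mu|\lesssim t^{-1}$. Then \eqref{E1} yields $\cE\lesssim t^{-p}$ for every $p<\frac72$. Apply \eqref{dy}.
\end{proof}

\section{Nonlinear selection argument}\label{s:nl}

We work in the frames $y=x-X(t)-h$, $h\in\R$, and put
\[
\sigma=c-\dot X,\qquad \varsigma=e^{\eta(X(t)-ct)}\sim t^{-3/2},\qquad \bU=(U,W)=e^{\eta y}\bu,\qquad\bV=\varsigma\bU .
\]
With $\cT=\partial_t+\sigma(\partial_y-\eta)-\cL_+$, equation \eqref{fhn} reads
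\[
\cT\bU=\mathbf n(\bU):=\big(e^{\eta y}(f(u)-\alpha u),\,0\big).
\]
Note that $(\partial_t+\sigma\partial_y-\cL_+)\bV=\varsigma\cT\bU$. We measure the position of the solution by
\[
\cN_h(t)=\sup_ye^{3\eta y/5}|u|=e^{-3\eta h/5}\cN_0(t).
\]
Fix a smooth cutoff $\chi_+$ equal to $0$ for $y\le0$ and to $1$ for $y\ge1$.

\subsection{The Gaussian tail and rigidity of the interface}

The next two lemmas are proved in Appendices~\ref{a:tail} and~\ref{a:liou}.

\begin{lemma}\label{l:tail}
There is a smooth function $\bP(y,t)$ such that, for $y\ge0$, $t\geq1$ and $j=0,1$,
\[
t^{3/2}|\cT\bP|+t^{-1/2}|\bP|\le Ce^{-y^2/8dt},\qquad |\partial_y^j(\bP-\bP_\infty)|\le Ct^{-1}\jy^3 .
\]
Moreover, $\mu(\varsigma\chi_+\bP)\to\mu_*:=2\sqrt\pi\,d^{3/2}(1-\eps/m^2)$.
\end{lemma}

\begin{lemma}\label{l:liou}
Let $u$ be a bounded solution of $u_t=u_{yy}+c_0u_y+f(u)$ for $t\le0$. If $e^{\eta_0y}u=Ay+o(y)$ as $y\to\infty$, uniformly in $t$, then $u\equiv q_A$.
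\end{lemma}

We need the following approximate version of Lemma~\ref{l:liou}.

\begin{lemma}\label{l:rig}
For all $C_1,\delta_1>0$ there is $\kappa>0$ with the following property. Let $0\le\eps\le\kappa$ and $|A|\le C_1$, and view a solution in a frame of speed $c-\sigma$. Suppose that for $t_1-1/\kappa\le t\le t_1$ we have $|\sigma|\le\kappa$, $|\bu|\le M$, $\|e^{-y_+/\ell_*}W\|\le C_1$, and
\[
\|e^{-y_+/\ell}(U-Ay_+)\|\le C_1\ell^{5/4}\qquad\text{for }\ell_*\le\ell\le1/\kappa .
\]
Then $\sup_ye^{3\eta y/5}|u(y,t_1)-q_A(y)|\le\delta_1$.
\end{lemma}

\begin{proof}
Suppose not. Take counterexamples with $\kappa\to0$ and convergent $A$, and shift $t_1$ to $0$.

In the laboratory frame $|w_t|\le C\eps$. So $w(y,t)$ differs by $O(\eps\tau)$ from a value of $w(\cdot,t-\tau)$ at a point shifted to the right by at least $c\tau/2$. By the bound on $W$, these values are small in $L^2_{\rm loc}$ when $\tau$ is large. Thus $w\to0$ in $L^2_{\rm loc}$, and a subsequence of $u$ converges locally uniformly to an ancient solution of the scalar equation.

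The bound for $\ell=\ell_*$ and the Lipschitz bound on $u$ give $|u|\le C'e^{-\frac23(\eta-1/\ell_*)y}$ for $y\geq0$. Since $\frac23\cdot\frac{19}{20}>\frac35$, the convergence holds in the weighted norm of the conclusion.

In the limit, $U-Ay$ solves the heat equation on $y>0$ with source $O(e^{-\eta_0y/5})$. Its $L^2(0,\ell)$-norm is $O(\ell^{5/4})$, uniformly in $t$. Interior estimates on parabolic cylinders of size $y/2$ give $U-Ay=O(y^{3/4})$. By Lemma~\ref{l:liou} the limit is $q_A$, a contradiction.
\end{proof}

\subsection{An upper bound on the front position}

Suppose that $|\bu|\le M$ and $\cN_h\le1$ on $[T,t]$. Then $\bV$ solves \eqref{L} with
\begin{equation}\label{art}
\cV=1_{y<0},\qquad \br=\varsigma\mathbf n(\bU)+(1_{y<0}V,0),\qquad|\br|\le Ct^{-3/2}e^{-\eta|y|/5}.
\end{equation}
Put $\Theta=\tn{\bV(T)}_T+T^{-1/8}$. For $t\ge2T$ and $\ell_*\le\ell\le\sqrt t$, Proposition~\ref{p:lin}(a),(c) with $\delta=\frac14$ gives
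\begin{equation}\label{apr}
\tn{\bV(t)}_t\le C\Theta,\qquad \|e^{-y_+/\ell}\bU(t)\|\le C\Theta\ell^{3/2}+C\ell^{5/4}.
\end{equation}

Call a family of solutions, possibly with different $\eps\in[0,\eps_0)$, \emph{uniform} if two conditions hold. First, $|\bu|\le M$ from a common time on. Second, $\sup_{t\le T}\|\bu(t)\|_\cX$ is bounded over the family for each $T$.

\begin{prop}\label{p:A}
On a uniform family, $\sup_{t\ge1}\cN_0(t)$ is bounded. Each member has an amplitude $A$ such that in the frame $h$
\begin{equation}\label{A}
\mu(\bV(t))=\mu_*Ae^{-\eta h}+O(t^{-1/2}),
\end{equation}
uniformly over the family for fixed $h$.
\end{prop}

\begin{proof}
If $\cN_0$ is unbounded, there are solutions $\bu_n$, times $t_n\to\infty$ and shifts $h_n\to\infty$ with
\[
\sup_{[1,t_n]}\cN_{h_n}=1,\qquad \cN_{h_n}(t_n)\ge\tfrac12 .
\]
For fixed $T$ we have $\tn{\bV_n(T)}_T=O(e^{-\eta h_n})\to0$. Thus $\Theta$ becomes as small as we wish if we take first $T$ and then $n$ large. By \eqref{apr}, Lemma~\ref{l:rig} applies with $A=0$, $\delta_1=\frac14$ and a universal $C_1$. This fixes a universal bound on $\eps_0$ and gives $\cN_{h_n}(t_n)\le\frac14$, a contradiction.

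Now \eqref{art} and \eqref{apr} hold for all large times in one fixed frame. By \eqref{QZ},
\begin{equation}\label{mudot}
\dot\mu=(Bv)(0)+\int_0^\infty\big(\sigma Q+y(r_1-Sr_2-\cV v)\big)\,dy .
\end{equation}
Apply this to $\bV$. We have $|V|\le\varsigma e^{2\eta y/5}$, and $\|Q\|_{L^1(0,\infty)}\lesssim t^{-1/2}$ by \eqref{dy}. So $|\dot\mu|\lesssim t^{-3/2}$, which gives \eqref{A} in this frame. Increasing $h$ by $k$ replaces $\bV(y)$ by $e^{-\eta k}\bV(y+k)$. By the same two bounds, this multiplies $\mu$ by $e^{-\eta k}$ up to $O(t^{-1/2})$.
\end{proof}

For fixed $t$, $\mu(\bV(t))$ is continuous in $\bu_0\in\cX$. The limit \eqref{A} is uniform on bounded sets, so $A$ is continuous.

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{t:main}(i) and (ii)]
\emph{Step 1: matching.} Put $A_h=Ae^{-\eta h}$, and let $h$ satisfy $\limsup\cN_h\le\frac12$. The function $\bV-A_h\varsigma\chi_+\bP$ solves \eqref{L} with $\cV=1_{y<0}$ and $\cF_\pm\le C(1+|A_h|)t^{-3/2}$. Its moment $\mu$ tends to zero. By Proposition~\ref{p:lin}(b),
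\begin{equation}\label{outer}
\tn{\bV-A_h\varsigma\chi_+\bP}_t\to0 .
\end{equation}
Since $\cN_h$ is bounded for every $h$, the same argument proves \eqref{outer} in every frame. In the present frame, Proposition~\ref{p:lin}(c) gives
\[
\limsup_{t\to\infty}\|e^{-y_+/\ell}(\bU-A_h\chi_+\bP_\infty)\|\le C(1+|A_h|)\ell^{5/4}\qquad(\ell\ge\ell_*).
\]
Restrict to $0<y<\ell$ and use $|U|\le e^{2\eta y/5}$. This gives $|A_h|\ell^{3/2}\le Ce^{\eta\ell}+C(1+|A_h|)\ell^{5/4}$. A large universal $\ell$ yields $|A_h|\le C$. So Lemma~\ref{l:rig} applies with a universal $C_1$. For a universal $\delta_1\le\frac18$, fixed below, and small $\eps_0$, we get
\begin{equation}\label{close}
\limsup_{t\to\infty}\ \sup_ye^{3\eta y/5}|u-q_{A_h}|\le\delta_1 .
\end{equation}

\emph{Step 2: a dichotomy.} If $\cN_0\to0$, then $|A_h|\le C$ for every $h$, so $A=0$. Otherwise choose $h$ with $\limsup\cN_h=\frac12$. Then \eqref{close} forces $1/C\le|A_h|\le C$. Hence
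\begin{equation}\label{dich}
A\ne0\quad\Longleftrightarrow\quad\limsup_{t\to\infty}\cN_0(t)>0 .
\end{equation}
This proves (ii) for $u$. If $A\neq0$, it also shows that $|x_\infty-h|\le C$. Pass to the frame $x_\infty$, in which the amplitude is $A_\pm$. Fix $\delta_1$ and then $\eps_0$ small. By \eqref{close} and Lemma~\ref{l:lim}(a), $|u-u_\pm|\le\frac12\delta_0e^{-3\eta y/5}$ for large $t$.

\emph{Step 3: decay.} Define
\[
\bar\bU=e^{\eta y}\bar\bu=e^{\eta y}\bu_\pm+A_\pm\chi_+(\bP-\bP_\infty).
\]
Since $\cL_+\bP_\infty=0$ and $\bu_\pm$ is a traveling wave, the residual $\cT\bar\bU-\mathbf n(\bar\bU)$ equals
\[
A_\pm\chi_+\cT\bP+A_\pm[\cT,\chi_+](\bP-\bP_\infty)+\sigma(\partial_y-\eta)e^{\eta y}\bu_\pm-\sigma A_\pm\chi_+(\partial_y-\eta)\bP_\infty+\mathbf n(e^{\eta y}\bu_\pm)-\mathbf n(\bar\bU).
\]
By Lemmas~\ref{l:lim} and~\ref{l:tail}, it is bounded by $Ct^{-3/2}1_{y>0}e^{-y^2/8dt}+Ct^{-1}e^{-\eta|y|/5}$.

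So $\bv=\varsigma(\bU-\bar\bU)$ solves \eqref{L} with the potential \eqref{pot}. This potential is admissible for large $t$ by Proposition~\ref{p:coer}(b). The forcing satisfies
\[
\cF_+\le Ct^{-9/4},\qquad\cF_-\le C(t^{-5/2}+t^{-3}s^{3/4}).
\]
Proposition~\ref{p:lin}(c) gives
\begin{equation}\label{final}
\|e^{-y_+/\ell_*}(\bU-\bar\bU)(t)\|\lesssim\tn{\bv(t/2)}_{t/2}+t^{-1+\delta}.
\end{equation}
By \eqref{outer}, the right side tends to zero. If $\bu_0$ is steep, the forward energy of $\bv$ is finite at large times. Proposition~\ref{p:lin}(d) then shows that the right side is $O(t^{-1+\delta})$.

\emph{Step 4: pointwise bounds.} Parabolic estimates on unit cylinders convert \eqref{final} into the same bound for $e^{-y_+/\ell_*}|U-\bar U|$. Since $\omega|\bar u-u_\pm|\le C/t$, this proves (i) for $u$. For $w$, compare
\[
w(x,t)=e^{-\eps\gamma t}w_0(x)+\eps\int_0^te^{-\eps\gamma\tau}u(x,t-\tau)\,d\tau,\qquad w_\pm(y)=\eps\int_0^\infty e^{-\eps\gamma\tau}u_\pm(y+c\tau)\,d\tau .
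\]
For $\tau\le t/2$, use $X(t)-X(t-\tau)=c\tau+O(\tau/t)$ and $\omega(y)\le e^{-\eta c\tau/2}\omega(y+c\tau)$. The remaining terms are exponentially small in the weight $\omega$, because $\cN_0$ is bounded and $\bu_0\in\cX$. The same formula gives (ii) for $w$.
\end{proof}

\subsection{Nonvanishing of the amplitude}

\begin{proof}[Proof of Theorem~\ref{t:main}(iii) and (iv)]
Openness follows from continuity. Take $\phi\in C_c^\infty(1,2)$ with $\phi\ge0$ and $\int x\phi=1$. For $b\in\R$, consider
\[
\bu_0^R=\bu_0+\big(bR^{-2}e^{-\eta x}\phi(x/R),\,0\big),\qquad R\ge1 .
\]
Then $\|\bu_0^R-\bu_0\|_\cX\le C|b|$, so these data generate a uniform family.

Fix $T$. In the frame $y=x-ct$, the difference $\bv=e^{\eta y}(\bu^R-\bu)$ solves \eqref{L} on $[0,T]$ with $\sigma=0$, $\br=0$ and $|\cV|\lesssim e^{-\eta y_+}$. Gronwall's inequality gives $\|\bv\|_{L^\infty}\lesssim R^{-2}$ and $\|\bv\|_{L^1}\lesssim R^{-1}$. The identity \eqref{mudot} does not require admissibility, and it shows that $\mu(\bv(T))=b+O(R^{-2})$. Passing to the frame $X(T)$ changes this by $O(R^{-1})$. In \eqref{A}, let $R\to\infty$ and then $T\to\infty$. We obtain
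\begin{equation}\label{bump}
A(\bu_0^R)\longrightarrow A(\bu_0)+b/\mu_*\qquad(R\to\infty).
\end{equation}
Since $b$ is arbitrarily small and the perturbation has compact support, (iii) follows.

For (iv), let $u_0\ge0$; the other sign is treated in the same way. The solutions with data $(u_0,0)$ and small $\eps\ge0$ form a uniform family. By \eqref{A}, the amplitude is continuous in $\eps$. So it suffices to treat $\eps=0$ and $w\equiv0$, where \eqref{dich} and \eqref{bump} remain valid.

Applying \eqref{bump} at the zero solution gives a compactly supported $\underline u_0$ with $0\le\underline u_0\le\frac12(1-a)$ and nonzero amplitude. By the hair trigger effect \cite{AW}, $u(\cdot,t)\to1-a$ locally uniformly. So $u(\cdot,t_1)\ge\underline u_0$ for some $t_1$. The scalar comparison principle and \eqref{dich} give $A\ne0$. Finally, $A\ge0$ because $Q=V\ge0$.
\end{proof}

\subsection{Global stability}

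\begin{proof}[Proof of Theorem~\ref{t:stab}]
Use the frames $y=x-ct-h$ with $h\ge0$, and define $\cN_h$ in these frames. Put $\bv=e^{\eta y}(\bu-\bu_\pm(\cdot+h))$.

While $|\bu|\le M$ and $\cN_h\le1$, the function $\bv$ solves \eqref{L} with $\sigma=0$, $\cV=1_{y<0}$ and $|\br|\le Ce^{-\eta|y|/5}$. Proposition~\ref{p:lin}(a) gives $t^{-3/2}\tn{\bv(t)}_t\lesssim t^{-1/8}$, uniformly in $h\geq0$. By Proposition~\ref{p:lin}(c), Lemma~\ref{l:rig} applies at large times with $A=A_\pm e^{-\eta h}$ and a universal $C_1$.

As in Proposition~\ref{p:A}, a sequence $h_n\to\infty$ of running maxima leads to a contradiction. So $\cN_0$ is bounded. Let $h\ge0$ be minimal with $\limsup\cN_h\le\frac12$. Then \eqref{close} holds with $A_h=A_\pm e^{-\eta h}$, and it forces $h\le C$.

Therefore, in the frame $h=0$, the potential \eqref{pot} with $\bar u=u_\pm$ is eventually admissible. With this potential $\br=0$. Proposition~\ref{p:lin}(d) and (c) give $\|e^{-y_+/\ell_*}\bv(t)\|\lesssim t^{-3/2}$. We conclude as in Step 4 above.
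\end{proof}

\section{The pattern in the wake}\label{s:wake}

In this section $\eps$ is fixed, and all constants may depend on it. Let $\bp$ be the translate of $\bu_{\rm wt}$ that $\bu_\pm$ approaches, and let $L$ be its period. Put
\[
\cL=D\partial_y^2+c\partial_y+\bF'(\bp),
\]
and let $\hat\cL(\nu)=e^{-\nu y}\cL e^{\nu y}$ act on $L$-periodic functions. We use the following facts from \cite{Sync}; see also \cite[Theorem 2.1(i)]{Spec}.
\begin{itemize}
\item For $|k|\le\pi/L$, the spectrum of $\hat\cL(ik)$ lies in $\{\mathrm{Re}\,\lambda\le-\theta k^2\}$.
\item The only spectrum of $\hat\cL(0)$ on the imaginary axis is the algebraically simple eigenvalue $0$.
\end{itemize}
This eigenvalue continues as $\lambda(\nu)=-c_g\nu+O(\nu^2)$, and $c_g<0$ by \cite{CS}. Differentiating the eigenvalue equation at $\nu=0$ gives a periodic function $\mathbf q$ with
\begin{equation}\label{q}
\cL\mathbf q=-(c+c_g)\bp'-2D\bp'' .
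\end{equation}
The following estimates are standard \cite{JZ,ACRS}. A proof is in Appendix~\ref{a:bloch}.

\begin{lemma}\label{l:bloch}
\begin{enumerate}
\item[(a)] For each small $\nu>0$, $e^{t\cL}$ decays exponentially in the norm $\|e^{\nu y}\cdot\|$.
\item[(b)] We have $e^{t\cL}=\bp's_p(t)+\tilde S(t)$, where $s_p(t)=0$ for $t\le1$. For $j+l\ge1$,
\[
(1+t)^{\frac14}\|s_p\bg\|+(1+t)^{\frac12}\|s_p\bg\|_{L^\infty}+(1+t)^{\frac34}\big(\|\partial_y^j\partial_t^ls_p\bg\|+\|\tilde S\bg\|\big)\le C_{j,l}\|\bg\|_{L^1\cap L^2}.
\]
\end{enumerate}
\end{lemma}

The idea is to construct a solution that receives the same input from the interface as $\bu$, but starts with a clean wake. We control it by the phase modulation method of \cite{JZ,ACRS}. Proposition~\ref{p:coer}(a) then shows that $\bu$ follows it.

\begin{proof}[Proof of Theorem~\ref{t:wake}]
Let $0<\delta\le\frac1{24}$ and use the frame $h=x_\infty$. All spatial derivatives of $\bu$ are bounded uniformly in time. This follows by alternating parabolic smoothing for $u$ with the damped equation for $w$.

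\emph{Step 1: an auxiliary solution.} Fix $\nu>0$ as in Lemma~\ref{l:bloch}(a), smaller than the rate at which $\bu_\pm-\bp$ decays at $-\infty$. Let $\delta_2\le\delta_0/2$ be small. Put
\[
\chi(y)=\chi_+(-y-R),\qquad\bb=\bp+\chi(\bu_\pm-\bp),\qquad \bh=\chi(\bu-\bu_\pm),
\]
with $R$ so large that $|\bb-\bp|\le\delta_2$. Define $\bg$ by
\begin{equation}\label{h}
\bh_t=D\bh_{yy}+c\bh_y-\sigma\chi(\bp'+\bh_y)+\bF(\bb+\bh)-\bF(\bb)+\bg .
\end{equation}
Then $\bg=0$ for $y\ge-R$, and $\bg=-\sigma(\bu_\pm'-\bp')$ for $y\le-R-1$. By Theorem~\ref{t:main}(i) and interpolation, $\|\bg\|_{L^1\cap L^2}\lesssim t^{-1+\delta}$. Also, $\bg$ is bounded in every $H^n$.

Let $t_1$ be large and $t_0=(1-\kappa_0)t_1$, with $\kappa_0$ small. Put $\tilde\chi=\chi-\chi(\cdot+t_1)$. Let $\tilde\bh$ solve \eqref{h} with $\chi$ replaced by $\tilde\chi$, with the same $\bb$ and $\bg$, and with $\tilde\bh(t_0)=0$.

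As long as $|\tilde\bh|\le\delta_2$, the smoothing argument above bounds all derivatives of $\tilde\bh$, and gives
\begin{equation}\label{Hn}
\|\tilde\bh(t)\|_{H^n}\lesssim1+\sup_{[t_0,t]}\|\tilde\bh\| .
\end{equation}
Moreover, $(\partial_t-\cL)\tilde\bh=O(\delta_2|\tilde\bh|)+O(\sigma\tilde\chi)+\bg$. For small $\delta_2$, Lemma~\ref{l:bloch}(a) gives $\|e^{\nu y}\tilde\bh\|\lesssim t_1^{-1+\delta}$. Hence $\tilde\bu=\bp+\tilde\bh$ solves
\begin{equation}\label{ut}
\tilde\bu_t=D\tilde\bu_{yy}+(c-\sigma\tilde\chi)\tilde\bu_y+\bF(\tilde\bu)+\tilde\bg,\qquad\|\tilde\bg\|_{L^1\cap L^2}\lesssim t_1^{-1+\delta},
\end{equation}
because $|\tilde\bg-\bg|\le C|\bb-\bp||\tilde\bh|$.

\emph{Step 2: phase modulation.} Define
\[
\Psi(y,t)=-\int_{t_0}^t\sigma(t')\,\tilde\chi\big(y-c_g(t-t')\big)\,dt',\qquad\text{so that}\quad\Psi_t+c_g\Psi_y=-\sigma\tilde\chi .
\]
This function is supported in $|y|\lesssim t_1$. It satisfies $|\Psi|\le C\kappa_0$ and $|\partial_y^j\Psi|\lesssim1/t_1$ for $j\ge1$. Integrating by parts in $t'$, we see that $\Psi_{yy}$, $\Psi_{yyy}$ and $\Psi_{yt}$ are $O(1/t_1)$ in $L^1\cap L^2$.

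With $\psi$ to be chosen, put
\[
\varphi=\Psi+\psi,\qquad \bv=\tilde\bu(y-\varphi,t)-\bp(y),\qquad\bz=\bv-\Psi_y\mathbf q .
\]
The change of variables replaces $\partial_y$ in \eqref{ut} by $\nabla=(1-\varphi_y)^{-1}\partial_y$, and $\partial_t$ by $\partial_t+\varphi_t\nabla$. Expanding,
\[
(\partial_t-\cL)(\bv+\varphi\bp')=-\sigma\tilde\chi\bp'+\mathbf N+\tilde\bg(y-\varphi,t)+O\big(\sigma|\tilde\chi(y-\varphi)-\tilde\chi(y)|\big).
\]
Here $\mathbf N$ is at least quadratic in $\bv,\bv_y,\bv_{yy},\varphi_y,\varphi_{yy}$ and $\varphi_t+\sigma\tilde\chi$, and it is affine in $\bv_{yy}$. By \eqref{q},
\[
(\partial_t-\cL)(\Psi\bp'+\Psi_y\mathbf q)=-\sigma\tilde\chi\bp'+O(|\Psi_{yy}|+|\Psi_{yyy}|+|\Psi_{yt}|).
\]
Subtracting, we get $(\partial_t-\cL)(\bz+\psi\bp')=\bG$. While $|\varphi|\le1$ and $|\varphi_y|\le\frac12$,
\begin{equation}\label{G}
\|\bG\|_{L^1\cap L^2}\lesssim t_1^{-1+\delta}+\big(\|\bv\|_{H^2}+\|\varphi_y\|_{H^2}+\|\psi_t-c_g\Psi_y\|_{H^1}\big)^2,
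\end{equation}
provided the bracket is at most $1$. We choose
\[
\psi(t)=\int_{t_0}^ts_p(t-t')\bG(t')\,dt',\qquad\text{so that}\qquad\bz(t)=\int_{t_0}^t\tilde S(t-t')\bG(t')\,dt' .
\]
Since $s_p$ vanishes on $[0,1]$, this determines $\psi$ successively on unit time intervals.

Assume that $|\tilde\bh|\le\delta_2$ and $\|\bG\|_{L^1\cap L^2}\le t_1^{-1+2\delta}$ on $[t_0,t]$. Lemma~\ref{l:bloch}(b) gives, for each $n$,
\[
\|\psi\|\lesssim1,\qquad\|\psi\|_{L^\infty}\lesssim t_1^{-1/2+2\delta},\qquad\|\bz\|+\|\psi_y\|_{H^n}+\|\psi_t\|_{H^n}\lesssim t_1^{-2/3}.
\]
Then $\|\tilde\bh\|\lesssim\|\bv\|+\|\varphi\|\lesssim t_1^{1/2}$, so \eqref{Hn} gives $\|\bz\|_{H^{14}}\lesssim t_1^{1/2}$. Interpolation yields $\|\bz\|_{H^2}\lesssim t_1^{-1/2}$. Thus the bracket in \eqref{G} is $O(t_1^{-1/2})$, and
\[
\|\bG\|_{L^1\cap L^2}\lesssim t_1^{-1+\delta},\qquad|\tilde\bh|\le C\kappa_0+o(1).
\]
For small $\kappa_0$ and large $t_1$, both assumptions are strictly improved. By continuity they hold on $[t_0,t_1]$. In particular,
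\begin{equation}\label{ht}
\tilde\bh(y,t_1)=\bp\big(y+\Psi(y,t_1)\big)-\bp(y)+O(t_1^{-1/2+2\delta}).
\end{equation}

\emph{Step 3: comparison with $\bu$.} Let $(v,W)=e^{\eta y}(\bh-\tilde\bh)$ and $\mathcal J=\|v\|^2+\eps^{-1}\|W\|^2$. The coupling terms cancel in $\dot{\mathcal J}$. The drift contributes $O(\mathcal J/t_1)$, and the term with $\chi-\tilde\chi$ is supported in $y\le-t_1$. Since $|\bb+\tilde\bh-\bp|\le\delta_0$, Proposition~\ref{p:coer}(a) applies and gives
\[
\dot{\mathcal J}\le-\theta\mathcal J+O(e^{-2\eta t_1}).
\]
As $\mathcal J(t_0)$ is bounded, $\mathcal J(t_1)$ is exponentially small in $t_1$, at a rate independent of the data. Derivatives are bounded, so $\bh-\tilde\bh$ is uniformly exponentially small on $y\ge-\kappa t_1$, for a small $\kappa\le|c_g|\kappa_0$.

For $-\kappa t_1\le y\le-R-1$ we have $\bu=\bu_\pm+\bh$ and
\[
\Psi(y,t_1)=\frac3{2\eta}\log\Big(1-\frac{y_-}{|c_g|t_1}\Big)+O(t_1^{-1/2}).
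\]
Since $|\Psi|\lesssim|y|/t_1$, replacing $\bp$ by $\bu_\pm$ in \eqref{ht} costs $O(1/t_1)$. This proves the theorem in this range. For $y\ge-R-1$ it follows from Theorem~\ref{t:main}(i).
\end{proof}

\section{Discussion}\label{s:disc}

\paragraph{Exceptional data.} The restriction to generic data is necessary. By \eqref{bump}, there are compactly supported data of both signs of $A$. Along a path joining them and avoiding zero, $A$ must vanish, and there \eqref{conv} fails for every $x_\infty$. We have not classified the dynamics on $\{A=0\}$. We also do not know whether the threshold in Theorem~\ref{t:main}(iv) can be chosen independently of $u_0$.

\paragraph{The far wake.} Theorem~\ref{t:wake} says nothing about $y<-\kappa t$. Some restriction of this kind is needed, since our data may be compactly supported. For the same reason, Theorem~\ref{t:stab} does not replace the estimates on the whole line that \cite{ACRS} obtains for small perturbations.

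\paragraph{Other systems.} The proof uses the cubic nonlinearity and the smallness of $\eps$ in Proposition~\ref{p:coer} and Lemmas~\ref{l:en} and~\ref{l:rig}. It does not prove \cite[Conjecture 6.5]{AHS} for general systems under spectral assumptions alone. It also does not cover the pulled fronts that coexist with pushed fronts when $a<\frac13$.

\appendix

\section{Construction of the Gaussian tail}\label{a:tail}

\begin{proof}[Proof of Lemma~\ref{l:tail}]
The symbol $\cL_+(k)$, obtained by replacing $\partial_y$ with $k$, has a simple eigenvalue $dk^2+d_3k^3+O(k^4)$ near $k=0$. Write its eigenvector as $(1,\varpi(k))$. Let $\varpi_3$ be the cubic Taylor polynomial of $\varpi$, and put $\bP=(P,\varpi_3(\partial_y)P)$. Note that $P=y$ gives $\bP_\infty$. Up to derivatives of $P$ of order at least four, $\cT\bP$ is obtained by applying $(1,\varpi_3(\partial_y))$ to
\begin{equation}\label{scal}
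P_t+\sigma(P_y-\eta P)-dP_{yy}-d_3P_{yyy}.
\end{equation}
Write $\sigma=\frac3{2\eta t}-\frac b2t^{-3/2}$ with $b=3\sqrt\pi/(\eta^2\sqrt d)$. Take
\[
P=\sqrt{dt}\,P_0(\zeta)+P_1(\zeta),\qquad\zeta=y/\sqrt{dt},\qquad P_0=\zeta e^{-\zeta^2/4}.
\]
The terms of order $t^{-1/2}$ in \eqref{scal} cancel. Those of order $t^{-1}$ cancel if
\[
P_1''+\frac\zeta2P_1'+\frac32P_1=g:=\frac3{2\eta}P_0'+\frac{\eta b\sqrt d}2P_0-\frac{d_3}dP_0''' .
\]
Let $P_1$ be the solution with $P_1(0)=P_1'(0)=0$. With $H=\zeta^2-2$ and $G=e^{-\zeta^2/4}$, the equation reads
\[
\Big(H^2G\,\big(P_1/(HG)\big)'\Big)'=\Big(HP_1'-H'P_1+\frac\zeta2HP_1\Big)'=Hg .
\]
The integrals of $HP_0'$, $HP_0$ and $HP_0'''$ over $(0,\infty)$ are $-4\sqrt\pi$, $4$ and $0$. So our value of $b$ is exactly the one for which $\int_0^\infty Hg=0$. Integrating from $+\infty$, we conclude that $P_1$ and its derivatives are bounded by polynomials times $G$.

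All remaining terms of $\cT\bP$ are $t^{-3/2}$ times functions with such bounds. The estimate for $\bP-\bP_\infty$ follows from $P_0=\zeta+O(\zeta^3)$ and $P_1=O(\zeta^2)$. Finally, to leading order $Q=(1-\eps/m^2)ye^{-y^2/4dt}$, which gives $\mu_*$.
\end{proof}

\section{Ancient solutions of the scalar equation}\label{a:liou}

\begin{proof}[Proof of Lemma~\ref{l:liou}]
Comparison with spatially constant solutions gives $-a\le u\le1-a$. We first prove an ordering property.

\emph{Claim.} Let $u_1,u_2$ be as in the lemma, with amplitudes $A_2>\max\{A_1,0\}$ and with $u_2\ge0$. Then $u_1\le u_2$.

The function $u_2$ is bounded below by a positive constant on some unit interval, for all $t$. In the laboratory frame, every point further to the left passed through the center of this interval at an earlier time. By the hair trigger effect \cite{AW}, $u_2$ is bounded away from zero on left half-lines, and it tends to $1-a$ as $y\to-\infty$, uniformly in $t$.

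Let $u_2^h=u_2(\cdot-h,\cdot)$. Choose $R$ such that $f'\le-\theta$ between $\inf_{y\le-R}u_2$ and $1-a$. Suppose $u_1\le u_2^h$ at $y=h-R$ for all $t$. Then on $y\le h-R$, the function $(u_1-u_2^h)_+$ is a bounded ancient subsolution of a damped heat equation with zero boundary values. So it vanishes.

For large $h$, the tail asymptotics give $u_1\le u_2^h$ on $y\ge h-R$, hence everywhere. Let $h_*\ge0$ be the infimum of the $h\ge0$ for which this ordering holds, and suppose $h_*>0$. Since $A_2>A_1$, there is $R'$ such that $u_1<u_2^h$ on $y\ge R'$ for all $0\le h\le h_*$.

The infimum of $u_2^{h_*}-u_1$ over $h_*-R-1\le y\le R'$, $t\le0$, must be zero. Otherwise we could decrease $h$, by uniform continuity and the preceding observation. Pass to a limit of time translates in which the infimum is attained. By the strong maximum principle, the two limits coincide at earlier times. This is impossible, because their amplitudes differ. So $h_*=0$, which proves the claim.

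The claim also holds for $-u$, with $a$ replaced by $1-a$. So we may assume $A\ge0$. Applied to $-u$, the claim gives $u\ge q_{A'}$ for all $A'<0$, and hence $u\ge0$. It then gives $u\le q_{A'}$ for $A'>A$, and $u\ge q_{A'}$ for $0<A'<A$. Let $A'\to A$.
\end{proof}

\section{Semigroup estimates for the wave train}\label{a:bloch}

\begin{proof}[Proof of Lemma~\ref{l:bloch}]
Expand $e^{t\hat\cL(\nu)}$ in a Dyson series around its diagonal constant-coefficient part. Every term except the damped transport $e^{t(c\partial_y+c\nu-\eps\gamma)}$ in the second component contains a heat semigroup on the circle, and is compact. The series is continuous in $\nu$ in operator norm.

So for small $|\mathrm{Re}\,\nu|$, the spectrum of $e^{\hat\cL(\nu)}$ outside a disc of radius less than $1$ consists of exponentials of eigenvalues of $\hat\cL(\nu)$. Use the spectral facts quoted in Section~\ref{s:wake} and compactness in $\mathrm{Im}\,\nu$. They show that $e^{t\hat\cL(\nu)}$ decays exponentially, uniformly in $\nu$, except on the eigenspace of $\lambda(\nu)$ for $\nu$ near $0$.

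For small real $k$ and small $\nu>0$, we have $\mathrm{Re}\,\lambda(ik-\nu)\le c_g\nu/2<0$. Plancherel's theorem for the Bloch transform gives (a).

For (b), let $\hat g(k)$ be the coefficient of the critical Bloch mode of $\bg$, so that $|\hat g(k)|\le C\|\bg\|_{L^1}$. Let $\phi$ be a smooth even cutoff near $k=0$, and define
\[
s_p(t)\bg=\chi_+(t-1)\int\phi(k)\,e^{iky+\lambda(ik)t}\,\hat g(k)\,dk .
\]
The critical eigenfunction is $\bp'+O(k)$, and $\mathrm{Re}\,\lambda(ik)\le-\theta k^2$. So the critical part of $\tilde S$, and each derivative of $s_p$ for $t\ge2$, carries an additional factor $k$. Plancherel's theorem and direct integration give the stated rates.
\end{proof}

\end{document}
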